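\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Contact Anosov flows and pseudo-Anosov mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to orbit equivalence, the contact Anosov flows with orientable invariant foliations on closed hyperbolic 3-manifolds. Each one comes from an essentially unique pseudo-Anosov mapping torus, punctured along its singular fibers, by a Dehn filling which satisfies one linear equation at every cusp. Every such filling occurs. The layered triangulation of the mapping torus, marked with a fibered class and the filling slopes, is a complete invariant of the flow.
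\end{abstract}

\maketitle

\section{Introduction}

To a pseudo-Anosov map whose singular points have been punctured, Agol \cite{A} attached a canonical layered triangulation of the mapping torus, and with it a complete invariant of the conjugacy class. He asked what such veering triangulations mean away from fibrations. It has since emerged that they encode pseudo-Anosov flows without perfect fits (see \cite{AT} and its references). An Anosov flow on a hyperbolic 3-manifold always has perfect fits, so it acquires a veering triangulation only after a choice of closed orbits has been drilled out. We show that contact Anosov flows on hyperbolic 3-manifolds are nevertheless classified by veering triangulations, with no choices, and indeed by the layered ones of \cite{A}.

The classification is as follows. Let $\varphi$ be a pseudo-Anosov map of a punctured surface $S$, whose invariant foliations are orientable and singular only at the punctures. Let $k$ be a positive integer such that $\varphi$ multiplies the orientations of these foliations by $(-1)^k$. On the $j$th boundary torus of the mapping torus, the stable prongs trace out a multicurve $d_j$. Fill each boundary torus along a slope $\mu_j$ with
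\begin{equation}\label{main}
\mu_j\cdot d_j=k\,\langle S,\mu_j\rangle+2,\qquad \langle S,\mu_j\rangle>0,
\end{equation}
where $\langle S,\mu_j\rangle$ is the intersection number with the fiber. We prove that the filled manifold is hyperbolic and carries a contact Anosov flow. We also prove that \emph{every} contact Anosov flow with orientable foliations on a closed hyperbolic 3-manifold arises in this way, from data which are unique up to conjugating and inverting $\varphi$ (Theorem \ref{triples}). The Anosov flow is not the one obtained by surgery on the suspension of $\varphi$. That flow is singular along the cores of the filling, and is transverse to the weak stable foliation of the Anosov flow.

An Anosov flow on a hyperbolic 3-manifold is orbit equivalent to a contact flow exactly when it is $\R$-covered \cite{Ba01,Marty}, and we work with the latter condition. Such flows were classified on circle bundles by Ghys \cite{Ghys} and on graph manifolds by Barbot \cite{Ba96}. On a hyperbolic manifold they are determined by the free homotopy classes of their closed orbits, and are finite in number \cite{BM,Marty}; see \cite{BTZ,GL} for recent, more general finiteness theorems. These results do not say which flows exist. Birkhoff sections \cite{Fried} present each flow by a pseudo-Anosov map, but in infinitely many ways.

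Our framework is Thurston's \cite{Th}. He identified $\R$-covered Anosov flows with certain group actions on the line, his extended convergence groups. He, Calegari \cite{Cal} and Fenley \cite{F02} constructed the transverse pseudo-Anosov flow. What we add is a description of the pseudo-Anosov flows which arise: their singular orbits must bound a Birkhoff section with prescribed multiplicities, and this suffices. To our knowledge neither implication has appeared before. Orderings and circle actions for surgeries on pseudo-Anosov flows were studied by Zung \cite{Zung} and Boyer--Gordon--Hu \cite{BGH}. The divisibility conditions in our examples are those found by Hu \cite{Hu} for the vanishing of an Euler class.

In Section \ref{circle} we match lifts of the circle action of a pseudo-Anosov flow with cohomology classes on the complement of its singular orbits. The classification is proved in Section \ref{flows}, and restated for mapping classes in Section \ref{triangulations}. Section \ref{example} treats two knots. One of these examples contradicts a published theorem, so we derive it a second time by an independent argument. In Section \ref{covers} we show that most Dehn fillings of a one-cusped layered veering triangulation have finite cyclic covers carrying Anosov flows.

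\section{Definitions}\label{definitions}

We fix notation and state the results on flows which we will quote.

Throughout, $M$ is a closed orientable hyperbolic 3-manifold with universal cover $\tilde M$, and $G=\pi_1(M)$. An \emph{orbit equivalence} is a homeomorphism carrying the oriented orbits of one flow to those of another. Two flows on $M$ are \emph{equivalent} if they are related by an orbit equivalence homotopic to the identity. Topological Anosov and pseudo-Anosov flows on $M$ are transitive \cite{BBM}, and hence orbit equivalent to smooth ones \cite{Shannon,AT}.

A \emph{pseudo-Anosov flow} $\Phi$ will always have at least one singular orbit. We write $\gamma_j$ for the singular orbits, and $p_j\geq3$ for their numbers of stable prongs. The \emph{orbit space} $\OO$ of the lifted flow on $\tilde M$ is a plane. It has a stable and an unstable singular foliation, both preserved by $G$. A stable leaf and an unstable leaf meet at most once.

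\begin{theorem}\label{boundary}
Let $\Phi$ be a pseudo-Anosov flow on $M$.
\begin{enumerate}
\item \cite{F12} The action of $G$ on $\OO$ extends to a closed disk $\OO\cup\partial\OO$. Every ray in a stable or unstable leaf converges to a point of $\partial\OO$, and distinct rays issuing from one point have distinct limits.
\item \cite{Bonatti,BBM} The action on $\partial\OO$ is minimal.
\item \cite{BBM} If a second pseudo-Anosov flow on $M$ has a conjugate action on its circle, then it is equivalent to $\Phi$ or to the reversed flow $-\Phi$.
\end{enumerate}
\end{theorem}

Blowing up each $\gamma_j$ to a torus gives a compact manifold $N$. It has a flow, still called $\Phi$, and a map $N\to M$ taking orbits onto orbits. The stable prongs of $\gamma_j$ meet the $j$th torus in a union $d_j$ of parallel closed orbits. Let $\mu_j$ be the meridian of $\gamma_j$. An orientation of $\OO$ orients $\mu_j$, as a counterclockwise loop about a singular point.

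A class $\beta\in H^1(N;\Z)$ is \emph{fibered} if it is represented by a map $\theta:N\to\R/\Z$ which is strictly increasing along all orbits. In that case $\beta=k[S]$, where $k\geq1$ and $S$ is a connected cross section. Its return map is pseudo-Anosov, with no singularities in the interior of $S$. Conversely, take the suspension of such a map and collapse the boundary tori along slopes $\mu_j$ with $|\mu_j\cdot d_j|\geq3$. This gives a pseudo-Anosov flow with $p_j=|\mu_j\cdot d_j|$, determined up to orbit equivalence by the map and the slopes \cite{Fried,Brunella}.

At a nonsingular point of $\OO$, a \emph{stable direction} is one of the two local orientations of the stable leaf. Stable directions define a double cover of $N$, with class $w\in H^1(N;\Z/2)$. Note that $w(\mu_j)\equiv p_j \pmod 2$.

\begin{definition}
Given an orientation of $\OO$, a class $\beta\in H^1(N;\Z)$ is \emph{canonical} if
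$$\beta(\mu_j)=p_j-2\ \text{ for all } j,\qquad\text{and}\qquad \beta\equiv w \pmod 2.$$
We call $(\Phi,\beta)$ a \emph{canonical pair} if $\beta$ is fibered, and is canonical for one of the two orientations of $\OO$. Its \emph{reverse} is the canonical pair $(-\Phi,-\beta)$.
\end{definition}

An Anosov flow is \emph{$\R$-covered} if the leaf space of its lifted weak stable foliation is a line. By a \emph{skew flow} we mean an $\R$-covered Anosov flow on $M$ whose weak foliations are transversely orientable.

\begin{theorem}[\cite{Ba95,F94}]\label{strip}
Let $X$ be a skew flow. There is an action $\rho$ of $G$ on $\R$, by increasing homeomorphisms commuting with $t\mapsto t+1$, such that the orbit space of $X$ is the strip
$$\{(a,c)\in\R^2 : a<c<a+1\}$$
with the diagonal action. The stable leaves are the level sets of $c$, and the unstable leaves are the level sets of $a$. Two skew flows are equivalent if and only if their strips are related by an equivariant homeomorphism preserving each foliation.
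\end{theorem}

\begin{theorem}[\cite{Th,Cal,F02,F13}]\label{regulating}
Let $X$ and $\rho$ be as above, and let $U:\tilde M\to\R$ send each point to its weak stable leaf. There is a pseudo-Anosov flow $\Phi$ on $M$ such that $U$ maps each lifted orbit of $\Phi$ onto $\R$ by an increasing homeomorphism. The action of $G$ on $\partial\OO$ is conjugate to the action on $\R/\Z$ induced by $\rho$.
\end{theorem}

The last sentence holds because both circles are the universal circle of the weak stable foliation of $X$; see \cite{F13} for $\partial\OO$ and \cite[\S7]{Th} for $\R/\Z$.

\section{Circle actions}\label{circle}

Fix a pseudo-Anosov flow $\Phi$ and an orientation of $\OO$, and identify $\partial\OO$ with $\R/\Z$ counterclockwise. A \emph{lift} is an action $\rho$ of $G$ on $\R$ covering the action on $\partial\OO$. Each $\rho(g)$ is increasing and commutes with $t\mapsto t+1$, so
\begin{equation}\label{defect}
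|(\rho(g)t-\rho(g)t')-(t-t')|<1\qquad\text{for all } t,t'\in\R.
\end{equation}

We study lifts by means of an infinite cyclic cover of the set $\OO^\circ$ of nonsingular points. Given a stable direction $v$, follow the leaf in that direction, taking the rightmost prong if a singular point is reached. Call the limit of this ray the \emph{end} of $v$. Let
$$E=\{(v,t): t\in\R \text{ lies over the end of } v\}.$$
Let $R\subset\OO^\circ$ be a small rectangle, and let $\ell$ be a nonsingular unstable leaf crossing it. At each point of $R$, the two stable directions have their ends in the two different open arcs of $\partial\OO-\partial\ell$. So the fiber of $E$ at each point of $R$ is in bijection with the set of components of the preimage of $\partial\OO-\partial\ell$ in $\R$. Different choices of $\ell$ give nested arcs, so these bijections are compatible, and they make $E$ a covering space of $\OO^\circ$.

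The fibers of $E$ are ordered by $t$. Passing to the next element defines a covering transformation $\zeta$, which acts simply transitively on each fiber and satisfies $\zeta^2(v,t)=(v,t+1)$. The quotient $E/\zeta^2$ is the space of stable directions.

\begin{lemma}\label{monodromy}
A small counterclockwise loop about a $p$-pronged point lifts to a path in $E$ from $e$ to $\zeta^{2-p}e$.
\end{lemma}
\begin{proof}
List the points of $\R$ over the ends of the stable prongs in increasing order as $t_i$, $i\in\Z$, so that $t_{i+p}=t_i+1$. Let $W_i$ be a small open sector at the singular point, between the prongs ending at $t_i$ and $t_{i+1}$. A stable leaf meeting $W_i$ has its ends in the arc between these two prongs. So over $W_i$ there are two consecutive sheets $e_i$ and $\zeta e_i$ on which $t\in[t_i,t_{i+1}]$.

Near the prong ending at $t_{i+1}$, both $\zeta e_i$ and $e_{i+1}$ point outward along that prong. If $\ell$ is an unstable leaf crossing the prong, both sheets correspond to the component which contains $t_{i+1}$. Thus $\zeta e_i$ continues across the prong to $e_{i+1}$. After $p$ crossings, $e_0$ has been continued to $\zeta^{-p}e_p=\zeta^{2-p}e_0$.
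\end{proof}

Let $\hat N\to N$ be the cover with group $G$ pulled back from $\tilde M\to M$. Its interior maps to $\OO^\circ$. Pull $E$ back to the interior and extend it over the boundary, to get an infinite cyclic cover $\hat E\to\hat N$. The function $t$ is defined on the interior of $\hat E$, and is constant along flow lines. It is bounded near every point of $\hat E$. For boundary points this follows from the description of the sheets in the last proof, since a small neighborhood of a point of $\partial\hat N$ meets at most two sectors.

A lift $\rho$ makes $G$ act on $\hat E$, commuting with $\zeta$. The quotient is an infinite cyclic cover of $N$. Define its class $\beta_\rho\in H^1(N;\Z)$ by requiring that a loop $\alpha$ lift to a path from $e$ to $\zeta^{-\beta_\rho(\alpha)}e$.

\begin{prop}\label{lifts}
The map $\rho\mapsto\beta_\rho$ is a bijection from lifts to canonical classes.
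\end{prop}
\begin{proof}
The class $\beta_\rho$ is canonical by Lemma \ref{monodromy} and the description of $E/\zeta^2$.

Conversely, let $\beta$ be canonical. Let $B\to N$ be the infinite cyclic cover with class $\beta$, and identify its quotient by $2\Z$ with the cover of stable directions. Since $\tilde M$ is simply connected, $H_1(\hat N)$ is generated by meridians. So the pullback of $B$ to $\hat N$ is isomorphic to $\hat E$. After composing with $\zeta$ if necessary, the isomorphism respects the projections to stable directions.

This transports the action of $G$ to $\hat E$. Each $g\in G$ acts by a map which commutes with $\zeta$ and covers the action of $g$ on stable directions. Every lift of $g|_{\partial\OO}$ to $\R$ also induces such a map. Since $\hat N$ is connected, any two such maps differ by a power of $\zeta^2$. Hence exactly one lift $\rho(g)$ induces the transported action of $g$. Then $\rho$ is a homomorphism, and the two constructions are mutually inverse.
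\end{proof}

For any lift $\rho$ there is a continuous equivariant function $U:\tilde M\to\R$, since the flat bundle $(\tilde M\times\R)/G$ has contractible fibers. We also regard $U$ as a function on $\hat N$. Given $\theta:N\to\R/\Z$, let $\Delta_T\theta(y)\in\R$ denote the total change in $\theta$ along the orbit segment from $y$ to $\Phi_Ty$.

\begin{lemma}\label{height}
Let $U$ be continuous and $\rho$-equivariant, and let $\theta$ be a continuous map representing $\beta_\rho$. There is a constant $C$ such that, for all $y\in\hat N$ and $T\in\R$,
$$\left|U(\Phi_Ty)-U(y)-\tfrac12\Delta_T\theta(y)\right|\leq C.$$
\end{lemma}
\begin{proof}
The map $\theta$ lifts to a continuous $G$-invariant function $s:\hat E\to\R$ with $s\circ\zeta=s-1$. Consider
$$D=U-t-\tfrac12s$$
on the interior of $\hat E$. It is invariant under $\zeta^2$. By (\ref{defect}), it changes by less than $1$ under any element of $G$. It is bounded near every point of $\hat E$, and the quotient of $\hat E$ by $G\times\langle\zeta^2\rangle$ is compact. So $D$ is bounded.

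Along a flow line, $t$ is constant and $s$ changes by $\Delta_T\theta$. This proves the estimate in the interior of $\hat N$, and it extends to the boundary by continuity.
\end{proof}

Say that a sequence of subsets of $\OO$ \emph{escapes} if each compact set meets only finitely many of them.

\begin{lemma}\label{escape}
Suppose $\beta_\rho$ is fibered. Let $g_n\in G$ be distinct, with $\rho(g_n)(0)$ bounded. Then $g_nK$ and $g_n^{-1}K$ escape, for every compact $K\subset\OO$.
\end{lemma}
\begin{proof}
It suffices to show that if $V\subset\OO$ is open and has compact closure, then $g_nV\cap V=\emptyset$ for large $n$. Choose a compact set $L\subset\hat N$ whose image in $\OO$ contains $V$. If $g_nV$ meets $V$, then it does so in a nonsingular point. So there are $y_n,y_n'\in L$ and $T_n\in\R$ with
$$g_ny_n=\Phi_{T_n}y_n'.$$
The numbers $U(g_ny_n)=\rho(g_n)U(y_n)$ and $U(y_n')$ are bounded. Take $\theta$ strictly increasing along orbits. By Lemma \ref{height}, $\Delta_{T_n}\theta(y_n')$ is bounded. Since $\Delta_1\theta$ has a positive minimum on $N$, the times $T_n$ are bounded as well. So $g_nL$ meets a fixed compact subset of $\hat N$, which can happen for only finitely many $n$.
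\end{proof}

Fix a metric on the closed disk $\OO\cup\partial\OO$. Call a subset of $\OO$ \emph{polygonal} if it is a connected union of finitely many segments and rays of stable and unstable leaves.

\begin{lemma}\label{small}
If $A$ is polygonal and $g_nA$ escapes, then $\diam g_nA\to0$.
\end{lemma}
\begin{proof}
It suffices to treat a single segment or ray, say a stable one. If the conclusion fails, then along a subsequence $g_nA$ contains points converging to two distinct points $q_1,q_2\in\partial\OO$. Ends of stable rays are dense in $\partial\OO$, by minimality. Choose a stable ray ending in each component of $\partial\OO-\{q_1,q_2\}$, and join their initial points by a compact path in $\OO$. The closure of the union separates $q_1$ from $q_2$.

For large $n$, the set $g_nA$ meets this union and misses the compact path. So it lies in one of two fixed stable leaves. But a leaf has finitely many prongs, each converging to a point, so an escaping sequence of connected subsets of a leaf has diameter tending to $0$. This is a contradiction.
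\end{proof}

\begin{prop}\label{convergence}
Suppose $\beta_\rho$ is fibered. Let $g_n\in G$ be distinct, with $\rho(g_n)(0)$ bounded. After passing to a subsequence, there is a point $q\in\partial\OO$ such that $\diam g_nJ\to0$ for every compact arc $J\subset\partial\OO-\{q\}$.
\end{prop}
\begin{proof}
Fix $x\in\OO$. By Lemma \ref{escape} we may assume that $g_n^{-1}x$ converges to a point $q\in\partial\OO$. By Lemmas \ref{escape} and \ref{small}, $g_n^{-1}P\to q$ for every compact polygonal set $P$ containing $x$.

Given $J$, choose two stable rays which end in the two components of $\partial\OO-(J\cup\{q\})$. Join them by finitely many leaf segments, to form a polygonal set $A$. Its closure $\bar A$ separates $J$ from $q$.

We claim that $g_nA$ escapes. Let $K\subset\OO$ be compact, and choose a compact polygonal set $P$ which contains $x$ and a closed curve surrounding $K$. The set $g_nA$ is connected and unbounded. If it meets $K$, then it meets $P$, and so $A$ meets $g_n^{-1}P$. This is impossible for large $n$, since $q\notin\bar A$.

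By Lemma \ref{small}, $g_n\bar A$ therefore lies in a half-disk $H_n$ along $\partial\OO$ with $\diam H_n\to0$. For large $n$, the set $\bar A$ separates $J$ from $g_n^{-1}x$, so $g_n\bar A$ separates $g_nJ$ from $x$. The complement of $H_n$ is connected and contains $x$. Hence $g_nJ\subset H_n$.
\end{proof}

\section{Anosov flows}\label{flows}

{\bf Main Construction:}

Let $(\Phi,\beta)$ be a canonical pair, and let $\rho$ be the lift with $\beta_\rho=\beta$. Let $G$ act diagonally, through $\rho$, on
$$Y=\{(a,b,c)\in\R^3 : a<b<c<a+1\}\cong\R^3.$$
The lines on which $a$ and $c$ are constant, oriented by increasing $b$, form an invariant foliation of $Y$. We will show that they are the lifted orbits of a skew flow $X(\Phi,\beta)$ on $M$.

\begin{prop}\label{proper}
The action of $G$ on $Y$ is free, properly discontinuous and cocompact. There is a homeomorphism $Y/G\to M$ inducing the identity on $G$.
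\end{prop}
\begin{proof}
Suppose that $g_n$ are distinct, and that $y_n\to y$ and $g_ny_n\to y'$ in $Y$. Then $\rho(g_n)(0)$ is bounded, by (\ref{defect}). Pass to a subsequence and take $q$ as in Proposition \ref{convergence}. The three coordinates of $y$ project to distinct points of $\partial\OO$, so two of them lie in the interior of a compact arc $J$ missing $q$. Since $\diam g_nJ\to0$, two coordinates of $y'$ project to the same point. This contradicts $y'\in Y$, so the action is properly discontinuous.

The action is free because $G$ is torsion-free. Thus $Y/G$ is an aspherical 3-manifold with $H_3(Y/G)=H_3(G)=\Z$, and so it is closed. It is irreducible because it is covered by $\R^3$. The last assertion is then the topological rigidity of hyperbolic 3-manifolds \cite{GMT}.
\end{proof}

The next proposition is due to Thurston \cite[\S7]{Th}. We include a short proof.

\begin{prop}\label{anosov}
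The oriented lines of $Y$ descend to the orbits of a flow which is equivalent to a skew flow on $M$. Its action on $\R$ is $\rho$.
\end{prop}
\begin{proof}
Parametrize the oriented foliation of the closed manifold $Y/G$ as a continuous flow, and lift a metric to $Y$. By cocompactness, there is $\epsilon>0$ such that any two points $(a,b,c)$ and $(a',b',c')$ within distance $\epsilon$ satisfy $a'<b<c'$.

Suppose two lifted orbits stay $\epsilon$-close for all positive time, after reparametrization. Letting $b\to c$ gives $c\leq c'$, and by symmetry $c=c'$. In the same way, orbits which stay close for all negative time have $a=a'$. So the flow is expansive.

An expansive flow on a closed 3-manifold is topologically pseudo-Anosov, possibly with no singular orbits \cite{IM,Paternain}. Here the local stable sets lie in the planes where $c$ is constant, and the local unstable sets lie in the planes where $a$ is constant. Hence there are no singular orbits, and these planes are the weak leaves. The flow is therefore topologically Anosov, with orbit space the strip $\{a<c<a+1\}$. It is equivalent to a smooth Anosov flow by \cite{Shannon}.
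\end{proof}

\begin{theorem}\label{classification}
The map $(\Phi,\beta)\mapsto X(\Phi,\beta)$ is a bijection from canonical pairs on $M$, up to equivalence and reversal, to skew flows on $M$, up to equivalence.
\end{theorem}
\begin{proof}
\emph{The map is well defined.} Equivalent pairs have conjugate lifts, and so give equivalent flows by Theorem \ref{strip}. Reversing a pair exchanges the two foliations of $\OO$ and reverses its orientation. The cover built from unstable directions is equivariantly isomorphic to $E$, by sending a lifted stable end to the next lifted unstable end. Reversing the orientation replaces $\zeta$ by $\zeta^{-1}$. So the lift belonging to $(-\Phi,-\beta)$ is the conjugate of $\rho$ by $t\mapsto-t$. The map $(a,c)\mapsto(-a-1,-c)$ then identifies the two strips equivariantly.

\emph{The map is onto.} Let $X$ be a skew flow, and take $\rho$, $U$ and $\Phi$ from Theorem \ref{regulating}. Orient $\OO$ so that $\R/\Z=\partial\OO$ runs counterclockwise. Then $\rho$ is a lift, and $\beta=\beta_\rho$ is canonical. We must show that $\beta$ is fibered.

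For each $y\in\hat N$, the quantity $U(\Phi_Ty)-U(y)$ increases to infinity with $T$. By Dini's theorem it does so uniformly on a compact fundamental domain, and then by (\ref{defect}) uniformly on $\hat N$. Let $\theta$ be any continuous map representing $\beta$. Lemma \ref{height} gives $T>0$ with $\Delta_T\theta>0$ on all of $N$. Now average along the flow, putting
$$\theta'(y)=\theta(y)+\frac1T\int_0^T\Delta_r\theta(y)\,dr.$$
This map is homotopic to $\theta$, and its derivative along the flow is $\Delta_T\theta/T>0$. So $(\Phi,\beta)$ is a canonical pair. The flows $X$ and $X(\Phi,\beta)$ have the same action on the strip, and so are equivalent.

\emph{The map is one-to-one.} Suppose $(\Phi_1,\beta_1)$ and $(\Phi_2,\beta_2)$ give equivalent flows, and let $\rho_1,\rho_2$ be their lifts. The equivalence induces a homeomorphism of strips. Its action on stable leaves is a homeomorphism $h$ of $\R$ conjugating $\rho_1$ to $\rho_2$. Since the two edges of one strip correspond to the two edges of the other, $h(t+1)=h(t)\pm1$. So $h$ descends to a conjugacy $\bar h$ between the two circle actions. By Theorem \ref{boundary}(3), after replacing the second pair by an equivalent pair or its reverse, we may assume that $\Phi_1=\Phi_2$. Then $\bar h$ is a homeomorphism of $\partial\OO$ commuting with $G$.

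We claim that $\bar h$ is the identity. A closed orbit of $X(\Phi_1,\beta_1)$ gives an element $g\neq1$ such that $\rho_1(g)$ has a fixed point. Apply Proposition \ref{convergence} to the powers of $g$, to obtain a subsequence and a point $q$. For this subsequence, $q$ is the only point with the stated property. Otherwise the circle would be a union of two arcs whose images both shrink to points. As $\bar h(q)$ has the same property, $\bar h(q)=q$. The fixed set of $\bar h$ is thus nonempty, closed and invariant, and the claim follows from minimality.

Finally, take $g\in G$ which translates a lifted closed orbit of $\Phi_1$ forward. By Lemma \ref{height}, both $\rho_1(g)$ and $\rho_2(g)$ have positive translation number. So $h$ is increasing, and the two pairs determine the same orientation of $\OO$. Then $h$ is an integer translation, so $\rho_1=\rho_2$ and $\beta_1=\beta_2$.
\end{proof}

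\section{Triangulations}\label{triangulations}

We now remove $M$ and $\Phi$ from the statement. Let $\varphi$ be an orientation-preserving pseudo-Anosov map of a connected oriented surface $S$ with at least one puncture. Call $\varphi$ \emph{fully punctured} if its foliations have no singularities in $S$. Let $N$ be the compact mapping torus. Orient the multicurves $d_j$ by the suspension flow, and count intersections on $\partial N$ so that a counterclockwise loop about a puncture crosses $d_j$ positively.

\begin{lemma}\label{hyperbolic}
If $\varphi$ is fully punctured and $|\mu_j\cdot d_j|\geq3$ for all $j$, then the Dehn filling $N(\mu)$ is hyperbolic.
\end{lemma}
\begin{proof}
By \cite{A}, $N$ has a veering triangulation. By \cite[Theorem 5.1]{AT}, $N(\mu)$ then carries a pseudo-Anosov flow in which the cores have $|\mu_j\cdot d_j|$ prongs, and which has no perfect fits relative to the cores. The cores are singular, so this flow has no perfect fits at all. Hence $N(\mu)$ is irreducible with infinite word hyperbolic fundamental group \cite{F12}, and it is hyperbolic by geometrization.
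\end{proof}

\begin{definition}
An \emph{Anosov triple} $(\varphi,k,\mu)$ consists of
\begin{itemize}
\item a fully punctured pseudo-Anosov map $\varphi$ with orientable foliations;
\item an integer $k\geq1$ such that $\varphi$ multiplies their orientations by $(-1)^k$;
\item a slope $\mu_j$ on each boundary torus of $N$, satisfying (\ref{main}).
\end{itemize}
Two triples are \emph{isomorphic} if there is a homeomorphism $N\to N'$ which takes $k[S]$ to $\pm k'[S']$ and takes slopes to slopes.
\end{definition}

\begin{theorem}\label{triples}
For every Anosov triple $(\varphi,k,\mu)$, the manifold $N(\mu)$ is hyperbolic and carries a skew flow. This gives a bijection between isomorphism classes of Anosov triples and orbit equivalence classes of skew flows on closed hyperbolic 3-manifolds.
\end{theorem}
\begin{proof}
Given a triple, (\ref{main}) implies $\mu_j\cdot d_j\geq3$, so $N(\mu)$ is hyperbolic. The suspension flow collapses to a pseudo-Anosov flow $\Phi$ with $p_j=\mu_j\cdot d_j$. Give $\OO$ the orientation induced from $S$. Then each $\mu_j$ is counterclockwise, because it crosses $d_j$ positively.

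The class $\beta=k[S]$ is fibered, and (\ref{main}) says that $\beta(\mu_j)=p_j-2$. The condition $\beta\equiv w\pmod2$ says that $w$ vanishes on $S$, and equals $k$ modulo $2$ on a loop which crosses $S$ once. These are exactly the orientability conditions in the definition of a triple. So $(\Phi,\beta)$ is a canonical pair. Reading this backwards, every canonical pair comes from a triple.

A homeomorphism $N\to N'$ taking $[S]$ to $\pm[S']$ is isotopic to one which takes the suspension flow to the suspension flow or its reverse. So triples are isomorphic exactly when their canonical pairs are orbit equivalent up to reversal. Now apply Theorem \ref{classification}.
\end{proof}

\begin{cor}\label{invariant}
A skew flow on a closed hyperbolic 3-manifold canonically determines a layered veering triangulation, together with a fibered class up to sign and a slope at each cusp. Two skew flows are orbit equivalent if and only if their triangulations are related by a combinatorial isomorphism preserving these markings.
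\end{cor}
\begin{proof}
Take the triangulation of $N$ constructed from $\varphi$ in \cite[\S4]{A}. It depends only on the conjugacy class of $\varphi$, and is unchanged when $\varphi$ is inverted. So an isomorphism of triples induces a combinatorial isomorphism preserving the markings. The converse is immediate.
\end{proof}

Since there are only finitely many combinatorial maps to check, isomorphism of triples is decidable. Thus one can list all skew flows on all closed hyperbolic 3-manifolds, without repetition, by listing marked layered triangulations.

\section{Examples}\label{example}

When $N$ has one cusp, the signs in (\ref{main}) can be arranged by choosing the orientations of $\mu$ and $S$. The condition becomes
$$|\mu\cdot d|=k\,|\langle S,\mu\rangle|+2,\qquad\langle S,\mu\rangle\neq0.$$
For a fibered knot in $S^3$ and the slope $a/b$, with $b\geq1$, we have $|\langle S,\mu\rangle|=|a|$.

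The $(-2,3,7)$ pretzel knot has a fully punctured monodromy of genus $5$, whose dilatation is Lehmer's number (see \cite{Tsang}). The foliations are orientable, the monodromy reverses their orientations, and $d$ is a single curve of slope $18$. So we need $|a-18b|=k|a|+2$ with $k$ odd and positive. This is solvable exactly when $a$ divides $9b-1$, and every such surgery carries a contact Anosov flow. These include the slopes $9-1/b$, which come from $k=1$. They converge to $9$, where the L-space surgeries on this knot begin \cite{OS}. An L-space has no transversely orientable taut foliation, so no skew flow exists from that slope on.

The figure-eight knot has monodromy $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and $d$ consists of two meridians. We need $2b=k|a|+2$ with $k$ even and positive, which gives the following.

\begin{cor}\label{eight}
If $b\geq2$ and $a$ divides $b-1$, then $a/b$ surgery on the figure-eight knot carries a contact Anosov flow.
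\end{cor}

\begin{rmk}
Corollary \ref{eight} contradicts the assertion in \cite{Yu} that non-integral surgeries on this knot carry no Anosov flows. We have not located the source of the discrepancy. Here is a second construction for the slopes $\pm(b-1)/b$, which uses nothing from this paper. It is in the spirit of \cite{BBMY}.

Let $Q$ be the square torus with one cone point of order $b$, with its conformal hyperbolic metric. The geodesic flow on $T^1Q$ is Anosov. The complement of the fiber over the cone point is $S_{1,1}\times S^1$, where the second coordinate is the Euclidean angle of a tangent vector. Near the cone point, the Euclidean coordinate is the $b$th power of an orbifold coordinate. So the meridian of the deleted fiber runs $b$ times around the puncture and $b-1$ times around $S^1$.

The horizontal and vertical circles farthest from the cone point are fixed by reflections, so they are geodesics. They lift to closed orbits lying in the pages at angles $0$ and $\pi/2$. Along each of these orbits, the page and the weak stable leaf are both transverse to the circle fibers, and so give the same framing. Fried surgeries \cite{Fried,Shannon} on the two orbits, with opposite signs, therefore produce an Anosov flow and change the monodromy to a product of opposite Dehn twists on two curves meeting once. This turns $S_{1,1}\times S^1$ into the figure-eight knot complement, with the $S^1$ factor as meridian. The new closed manifold is $\pm(b-1)/b$ surgery on the knot.
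\end{rmk}

\section{Finite covers}\label{covers}

It is an open question whether every closed hyperbolic 3-manifold has a finite cover with an Anosov flow. The divisibility and orientability conditions above can be removed by passing to covers, which answers the question for a large class of manifolds.

\begin{theorem}\label{virtual}
Let $\varphi$ be a fully punctured pseudo-Anosov map which permutes the punctures transitively. Let $\mu$ be a slope on $\partial N$, other than the boundary slope of the fiber, with $|\mu\cdot d|\geq3$. Then the hyperbolic manifold $N(\mu)$ has a finite cyclic cover carrying a contact Anosov flow.
\end{theorem}
\begin{proof}
Choose orientations so that $\langle S,\mu\rangle>0$ and $p=\mu\cdot d>0$, and put
$$\beta=\frac{p-2}{\langle S,\mu\rangle}\,[S]\in H^1(N;\Q).$$
Regard $\Z/2$ as a subgroup of $\Q/2\Z$. The homomorphism $\beta-w:\pi_1(N)\to\Q/2\Z$ has finite cyclic image. It vanishes on $\mu$, since $\beta(\mu)=p-2$ and $w(\mu)\equiv p$. So it defines a finite cyclic cover of $N(\mu)$.

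In this cover, the pullback of $\beta$ is integral and congruent to $w$ modulo $2$. Meridians lift to meridians, so the pullback is canonical. It is also fibered, being a positive multiple of a fibered class. Theorem \ref{classification} gives a skew flow on the cover, which is orbit equivalent to a contact flow by \cite{Marty}.
\end{proof}

The excluded slopes lie on finitely many lines in $H_1(\partial N)$. The theorem applies to every once-punctured torus bundle with pseudo-Anosov monodromy, and to every non-integral surgery on the figure-eight knot. It also applies to the surgeries on the $(-2,3,7)$ pretzel knot with $|a-18b|\geq3$ and $a\neq0$, including those which are L-spaces.

Bowden and Mann \cite{BoM} constructed hyperbolic manifolds with arbitrarily many Anosov flows. The classification shows that this is typical of covers.

\begin{cor}
If $M$ carries a skew flow, then $M$ has finite covers carrying arbitrarily many skew flows, no two of which are orbit equivalent.
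\end{cor}
\begin{proof}
Let $(\Phi,\beta)$ be the canonical pair of the flow. By \cite{A2}, after passing to a finite cover we may assume that there is a primitive class $\alpha\in H^1(M;\Z)$. For some $\epsilon>0$, the classes $\beta+r\alpha$ with $|r|<\epsilon$ lie in the same open fibered cone of $N$ as $\beta$. In the $m$-fold cyclic cover dual to $\alpha$, the class $\alpha/m$ becomes integral. It vanishes on meridians, so the classes $\beta+2i\alpha/m$ with $i\in\Z$ and $|2i/m|<\epsilon$ all give canonical pairs.

By Theorem \ref{triples}, the entropy $\frac1k\log\lambda(\varphi)$ of a canonical pair is an invariant of its skew flow, where $\lambda(\varphi)$ is the dilatation. It is unchanged under finite covers. Since $\alpha$ is not proportional to $\beta$, the reciprocal of the entropy of $\beta+r\alpha$ is a strictly concave function of $r$ \cite[\S5]{McM}. So it takes each value at most twice, and the number of inequivalent flows tends to infinity with $m$.
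\end{proof}

\section{Conclusion}

The classification leaves a number of problems open.

First, we have not shown that every closed hyperbolic 3-manifold is virtually Anosov. For skew flows, Theorem \ref{classification} turns this into the problem of finding a canonical pair on a finite cover. Virtual fibering does not supply one. A canonical class makes $\sum_j(p_j-2)[\gamma_j]$ null-homologous, which never happens for the suspension flow of a closed hyperbolic surface bundle.

Second, our results concern $\R$-covered flows on hyperbolic manifolds. On a toroidal manifold, one expects a description by reducible mapping classes, which should combine Theorem \ref{triples} with Barbot's results on graph manifolds. We know of no analogue for Anosov flows which are not $\R$-covered.

Third, the genus and the dilatation of $\varphi$ are now invariants of a contact Anosov flow. It would be good to express them in terms of the closed orbits of that flow, or of its contact structure. In the other direction, the closed orbits correspond to the conjugacy classes in $G$ for which $\rho$ has a fixed point, and it should be possible to read these from the layered triangulation.

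\begin{thebibliography}{99}

\bibitem{A} I. Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. \textbf{560} (2011), arXiv:1008.1606.

\bibitem{A2} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013).

\bibitem{AT} I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. \textbf{24} (2024).

\bibitem{Ba95} T. Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems \textbf{15} (1995).

\bibitem{Ba96} T. Barbot, \emph{Flots d'Anosov sur les vari\'et\'es graph\'ees au sens de Waldhausen}, Ann. Inst. Fourier \textbf{46} (1996).

\bibitem{Ba01} T. Barbot, \emph{Plane affine geometry and Anosov flows}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem{BBM} T. Barthelm\'e, C. Bonatti and K. Mann, \emph{Non-transitive pseudo-Anosov flows}, preprint, 2024.

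\bibitem{BM} T. Barthelm\'e and K. Mann, \emph{Orbit equivalences of $\R$-covered Anosov flows and hyperbolic-like actions on the line}, with an appendix joint with J. Bowden, Geom. Topol. \textbf{28} (2024).

\bibitem{BTZ} T. Barthelm\'e, C. C. Tsang and J. Zung, \emph{Finiteness of veering triangulations}, arXiv:2607.10398.

\bibitem{BBMY} F. B\'eguin, C. Bonatti, B. Ma and B. Yu, \emph{Construction of Anosov flows on fibered hyperbolic 3-manifolds}, preprint.

\bibitem{Bonatti} C. Bonatti, \emph{Action on the circle at infinity of foliations of $\R^2$}, preprint, 2023.

\bibitem{BoM} J. Bowden and K. Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ecole Norm. Sup. \textbf{55} (2022).

\bibitem{BGH} S. Boyer, C. McA. Gordon and Y. Hu, \emph{Recalibrating $\R$-order trees and $\mathrm{Homeo}_+(S^1)$-representations of link groups}, J. Topol. \textbf{17} (2024).

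\bibitem{Brunella} M. Brunella, \emph{Surfaces of section for expansive flows on three-manifolds}, J. Math. Soc. Japan \textbf{47} (1995).

\bibitem{Cal} D. Calegari, \emph{The geometry of $\R$-covered foliations}, Geom. Topol. \textbf{4} (2000).

\bibitem{F94} S. Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. \textbf{139} (1994).

\bibitem{F02} S. Fenley, \emph{Foliations, topology and geometry of 3-manifolds: $\R$-covered foliations and transverse pseudo-Anosov flows}, Comment. Math. Helv. \textbf{77} (2002).

\bibitem{F12} S. Fenley, \emph{Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry}, Geom. Topol. \textbf{16} (2012).

\bibitem{F13} S. Fenley, \emph{Rigidity of pseudo-Anosov flows transverse to $\R$-covered foliations}, Comment. Math. Helv. \textbf{88} (2013).

\bibitem{Fried} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology \textbf{22} (1983).

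\bibitem{GL} D. Gabai and L. Q. Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem{GMT} D. Gabai, G. R. Meyerhoff and N. Thurston, \emph{Homotopy hyperbolic 3-manifolds are hyperbolic}, Ann. of Math. \textbf{157} (2003).

\bibitem{Ghys} \'E. Ghys, \emph{Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems \textbf{4} (1984).

\bibitem{Hu} Y. Hu, \emph{Euler class of taut foliations and Dehn filling}, Comm. Anal. Geom. \textbf{31} (2023).

\bibitem{IM} T. Inaba and S. Matsumoto, \emph{Nonsingular expansive flows on 3-manifolds and foliations with circle prong singularities}, Japan. J. Math. \textbf{16} (1990).

\bibitem{Marty} T. Marty, \emph{Skewed Anosov flows in dimension 3 are Reeb-like}, preprint, 2023.

\bibitem{McM} C. McMullen, \emph{Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).

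\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{Paternain} M. Paternain, \emph{Expansive flows and the fundamental group}, Bol. Soc. Brasil. Mat. \textbf{24} (1993).

\bibitem{Shannon} M. Shannon, \emph{Hyperbolic models of transitive topological Anosov flows in dimension three}, preprint, 2021.

\bibitem{Th} W. Thurston, \emph{Three-manifolds, foliations and circles, I}, arXiv:math/9712268.

\bibitem{Tsang} C. C. Tsang, \emph{On the set of normalized dilatations of fully-punctured pseudo-Anosov maps}, arXiv:2306.10245.

\bibitem{Yu} B. Yu, \emph{Anosov flows on Dehn surgeries on the figure-eight knot}, Duke Math. J. \textbf{172} (2023).

\bibitem{Zung} J. Zung, \emph{Taut foliations, left-orderings, and pseudo-Anosov mapping tori}, Geom. Topol. \textbf{28} (2024).

\end{thebibliography}

\end{document}
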